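\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title{Strong approximation for cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
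Strong approximation is the extension of the Chinese remainder theorem to algebraic varieties. It forces a variety to be simply connected, and it implies that the integral points do not form a thin set. For simply connected log Calabi--Yau varieties, both strong approximation and non-thinness are open problems. We solve both for cluster varieties of any dimension, over any number field. We prove that the smooth locus of a cluster variety, with the frozen variables set to nonzero constants, has strong approximation away from some finite set of places if and only if its quiver has no isolated vertex. Over $\Q$ with trivial coefficients, the four primes $2,3,5,7$ work for all such quivers at once. It follows that these varieties have the integral Hilbert property once finitely many primes are inverted. The results are unconditional. Our examples include Grassmannians and friezes, hypersurfaces of Markoff--Hurwitz type, and varieties with a toric model.
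\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Chinese remainder theorem says that congruences modulo different primes can be solved simultaneously. A variety over a number field has \emph{strong approximation} off a finite set of places $S$ if the same is true for its points, where denominators are allowed at $S$. The basic examples are simply connected semisimple groups, by the theorem of Kneser and Platonov \cite{PR}. The theory has since been extended, with the Brauer--Manin obstruction taken into account, to homogeneous spaces \cite{CTX} and toric varieties \cite{CX}. In the other direction, Minchev \cite{Minchev} showed that a normal variety with strong approximation is simply connected. Corvaja and Zannier \cite{CZ} showed that simple connectedness is necessary even for the weaker \emph{Hilbert property}, which asks that the rational or integral points not form a thin set. They raised the converse problem: if a smooth simply connected variety has a Zariski dense set of such points, does it have the Hilbert property, possibly after enlarging the ground ring?

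For integral points, the borderline case of these problems is that of \emph{log Calabi--Yau} varieties. Here there is usually no large group acting, and integral points are expected to be very sparse. Most published work concerns surfaces. Coccia \cite{Coccia} proved the integral Hilbert property for affine cubic surfaces, and Harpaz \cite{Harpaz} studied the integral Hasse principle for certain log K3 surfaces. Colliot-Th\'el\`ene--Wei--Xu \cite{CTWX} and Loughran--Mitankin \cite{LM} found failures of local-global principles over $\Z$ for Markoff surfaces.

A large supply of log Calabi--Yau varieties in higher dimension comes from the \emph{cluster algebras} of Fomin and Zelevinsky \cite{FZ}, see \cite{GHK}. A cluster variety contains an open torus, so its $S$-integral points are Zariski dense as soon as there are infinitely many $S$-units. But the integral points of a torus form a thin set. To approximate, one needs points whose coordinates $x_1,\dots,x_n$ are not units, and then each $x_k$ has to divide a polynomial in the other coordinates.

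In this paper we prove strong approximation for cluster varieties over every number field, off a suitable finite set $S$. The frozen variables are set to constants, and the only hypothesis is that the quiver has no isolated vertex, which is also necessary. This settles the problem of Corvaja and Zannier for these varieties. The proof allows arbitrary squarefree exchange polynomials other than monomials. It does not cover all simply connected log Calabi--Yau varieties, and the statement can fail if no primes are inverted.

We take each $x_k$ to be a fixed number times a few primes, chosen so that the $S$-units fill out almost all of the residue field. The divisibility conditions then become conditions on power residue symbols, one at each prime. Reciprocity laws couple these conditions, and we uncouple them by placing primes of $S$ at suitable vertices. The use of primes at which the units are large goes back to Cooke and Weinberger's work on division chains \cite{CW}, which assumes the generalized Riemann hypothesis. The unconditional construction of such primes is due to Gupta and Murty \cite{GM}, and was developed by Heath-Brown \cite{HB}, Harper--Murty \cite{HM} and Murty--Petersen \cite{MP}. Zariski density of integral points on the varieties of division chains, which are closely related to cluster varieties of type $A$, was studied by Jordan and Zaytman \cite{JZ}.

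Section~\ref{sec:def} gives the definitions, and Section~\ref{sec:primes} constructs the primes we need. In Section~\ref{sec:Q} we work over $\Q$ and show that four primes suffice in every dimension, see Theorem~\ref{thm:Q}. In Section~\ref{sec:K} we treat arbitrary number fields and exchange polynomials, see Theorem~\ref{thm:K}. We deduce the Hilbert property and the converse statement in Section~\ref{sec:hilbert}, see Theorem~\ref{thm:iff}. We finish in Section~\ref{sec:ex} with three families of examples.

\section{Cluster varieties and strong approximation}\label{sec:def}

Throughout, $K$ is a number field, $K_v$ is its completion at a place $v$, and $\OO_v\subset K_v$ is the valuation ring when $v$ is finite. We let $T=\Gm^n$, with coordinates $x_1,\dots,x_n$.

\begin{definition}\label{def:X}
An \emph{exchange system} is a tuple $F=(F_1,\dots,F_n)$, where each $F_k$ is a nonzero squarefree non-unit of $K[x_i^{\pm1}:i\neq k]$. Let
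\[
R_k=K[x_i^{\pm1}:i\neq k][x_k,x_k']/(x_kx_k'-F_k),
\]
and let $V_k$ be the smooth locus of $\Spec R_k$. That is, we remove the locus where $x_k$, $x_k'$ and all partial derivatives of $F_k$ vanish. Each $V_k$ contains $T$ as the dense open set $x_k\neq0$. We let $X(F)$ be the result of gluing $V_1,\dots,V_n$ along $T$.
\end{definition}

For $j\ne k$ the rings $R_j$ and $R_k$ together generate $K[T]$, so $X(F)$ is separated. It is a smooth geometrically integral variety.

\begin{definition}\label{def:cluster}
Let $B=(b_{ij})$ be a skew-symmetrizable $n\times n$ integer matrix, and let $\gamma_1,\dots,\gamma_n\in K^*$. Put
\begin{equation}\label{eq:binomial}
y_k=\gamma_k\prod_i x_i^{b_{ik}},\qquad F_k=(1+y_k)\prod_{b_{ik}<0}x_i^{-b_{ik}}.
\end{equation}
Then $x_kx_k'=F_k$ are the exchange relations of a seed whose frozen variables have been set to constants. We call $\Spec R$ an \emph{affine cluster variety} if $R$ is a finitely generated $K$-algebra with
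\[
K[x_1,x_1',\dots,x_n,x_n']\subseteq R\subseteq R_1\cap\dots\cap R_n.
\]
The coefficients are \emph{trivial} if all $\gamma_k=1$. A vertex $k$ is \emph{isolated} if the $k$th column of $B$ is zero.
\end{definition}

\begin{remark}\label{rem:cluster}
By the Laurent phenomenon \cite{FZ} and \cite[Lemma 4.1]{BFZ}, every element of the upper cluster algebra lies in $R_k$. So $R$ may be the cluster algebra or the upper cluster algebra, whenever these are finitely generated. With trivial coefficients, the same results show that every cluster variable lies in $\Z[x_i^{\pm1}:i\neq k][x_k,x_k']$.

If no vertex is isolated, then \eqref{eq:binomial} is an exchange system and $V_k=\Spec R_k$. Inverting the $x_i$ with $i\neq k$ in $R$ gives $R_k$. Hence $X(F)$ is a dense open subset of the smooth locus of $\Spec R$.
\end{remark}

\begin{definition}
Let $S$ be a finite set of places of $K$, and let $\mathbf{A}^S$ be the ring of adeles with the components in $S$ omitted. A variety $Y$ has \emph{strong approximation off $S$} if $Y(K)$ is dense in $Y(\mathbf{A}^S)$.
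\end{definition}

Concretely, fix an integral model $\mathcal{Y}$ of $Y$. We ask that $Y(K)$ meet every set
\begin{equation}\label{eq:basic}
\prod_{v\in\Sigma}\Omega_v\times\prod_{v\notin S\cup\Sigma}\mathcal{Y}(\OO_v),
\end{equation}
where $\Sigma$ is a sufficiently large finite set of places disjoint from $S$, and each $\Omega_v\subset Y(K_v)$ is nonempty and open. This property persists when $S$ is enlarged.

\begin{definition}\label{def:good}
Let $v$ be a finite place at which the coefficients of $F$ are integral. A point $x\in T(K)$ is \emph{good at $v$} if one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item All $x_i$ are units at $v$.
\item For some $k$ we have $v(x_k)=1$, the other $x_i$ are units, $v(F_k(x))\geq1$, and some partial derivative of $F_k$ is a unit at $x$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:good}
A point which is good at $v$ is an $\OO_v$-point of the model of $X(F)$ given by the equations in Definition~\ref{def:X}. Since $X(F)$ is smooth, $T(K_v)$ is dense in $X(F)(K_v)$. So to prove strong approximation for $X(F)$, it is enough to approximate given points of $T(K_v)$, for $v\in\Sigma$, by a point of $T(K)$ which is good outside $S\cup\Sigma$.
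\end{remark}

The next lemma lets us pass from $X(F)$ to other varieties.

\begin{lemma}\label{lem:transfer}
Let $f:X(F)\to Y$ be a morphism of varieties such that $f(T(K_v))$ is dense in $Y(K_v)$ for all $v$. If $X(F)$ has strong approximation off $S$, then so does $Y$. This applies in particular when $Y$ is smooth and $X(F)$ is a dense open subset of $Y$.
\end{lemma}

\begin{proof}
Consider a set \eqref{eq:basic}. Enlarge $\Sigma$ so that $f$ extends to the integral models outside $S\cup\Sigma$. The open sets $f^{-1}(\Omega_v)$ are nonempty. So there is a point of $X(F)(K)$ which lies in all of them and is integral outside $S\cup\Sigma$. Its image lies in \eqref{eq:basic}.
\end{proof}

\section{Primes at which the $S$-units are large}\label{sec:primes}

Let $L$ be a number field, and write $N$ for the norm from $L$ to $\Q$. Let $W$ be an even positive integer.

\begin{definition}
For a prime $\ell$, a unit $\alpha\in(\OO_L\otimes\Z_\ell)^*$ is \emph{$W$-admissible} if $v_\ell(N\alpha-1)=v_\ell(W)$.
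\end{definition}

When $\ell\nmid W$, this just says that $N\alpha\not\equiv1\pmod\ell$. The following proposition is our only analytic input, and its proof follows \cite{GM}.

\begin{proposition}\label{prop:primes}
There is a number $r(L)$, with $r(\Q)=4$, for which the following holds. Let $\Gamma\subset\Q_{>0}$ be a finitely generated group of $W$-th powers, of rank at least $r(L)$. Let $P$ be a finite set of primes containing those which divide $W$ or ramify in $L$. For each $\ell\in P$, let $\alpha_\ell$ be a $W$-admissible unit. Then for every $C$ there is a totally positive $\pi\in\OO_L$, arbitrarily close to $\alpha_\ell$ for each $\ell\in P$, such that
\begin{enumerate}[label=(\alph*)]
\item $p=N\pi$ is a prime greater than $C$, and $p\equiv1\pmod W$;
\item all prime factors of $(p-1)/W$ are greater than $C$;
\item $\Gamma$ maps onto the group $(\F_p^*)^W$ of $W$-th powers modulo $p$.
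\end{enumerate}
\end{proposition}

We will use a special case of the Bombieri--Vinogradov theorem of Murty and Petersen.

\begin{theorem}[\cite{MP}]\label{thm:BV}
There is a number $\theta>0$, depending only on $L$, with the following property. Let $M/L$ be a finite abelian extension and let $\sigma\in\Gal(M/L)$. Let $\pi_\sigma(t;q)$ count the primes $\mathfrak{P}$ of $L$ with Frobenius element $\sigma$, with $N\mathfrak{P}\leq t$ and with $N\mathfrak{P}\equiv1\pmod q$. Then for every $A$,
\[
\sum_{\substack{q\leq t^\theta\\ M\cap\Q(\mu_q)=\Q}}\left|\pi_\sigma(t;q)-\frac{\operatorname{li}(t)}{\varphi(q)[M:L]}\right|\ll_{M,A}\frac{t}{(\log t)^A}.
\]
For $L=\Q$, any $\theta<1/2$ is allowed.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:primes}]
Choose a positive integer $r=r(L)$ and a number $\delta$ with
\[
\frac1{r+1}<\delta<\frac\theta2.
\]
For $L=\Q$ we can take $r=4$. Let $m$ be a high power of $\prod_{\ell\in P}\ell$, divisible by $W^2$. Choose a totally positive $\alpha\in\OO_L$ which is congruent to each $\alpha_\ell$ modulo $m$.

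Let $M$ be the narrow ray class field of $L$ modulo $m$, and let $\sigma$ correspond to the class of $(\alpha)$. Every prime $\mathfrak{P}$ with Frobenius element $\sigma$ has a totally positive generator $\pi\equiv\alpha\pmod m$. By admissibility, $(N\pi-1)/W$ is an integer prime to $m$.

The field $M$ is unramified over $\Q$ outside $m$, so $M\cap\Q(\mu_q)=\Q$ whenever $q$ is prime to $m$. We sieve the numbers $N\mathfrak{P}-1$, for $N\mathfrak{P}\le t$, by the primes not dividing $m$. This is a sieve of dimension one, with density function $1/\varphi(q)$. Its level of distribution is $t^\theta$, by Theorem~\ref{thm:BV}. The lower bound of the linear sieve \cite{Iwaniec} has the expected order of magnitude when we sieve up to $t^\delta$, because $\theta/\delta>2$. So there are $\gg t/(\log t)^2$ primes $\mathfrak{P}$ for which all prime factors of $(N\mathfrak{P}-1)/W$ are at least $t^\delta$. After discarding $O(t^{1/2})$ of them, (a) and (b) hold for large $t$.

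Suppose that (c) fails for one of these primes. Then the image of $\Gamma$ has index at least $t^\delta$ in $(\F_p^*)^W$, so it has at most $y=t^{1-\delta}$ elements. Fix multiplicatively independent $g_1,\dots,g_r\in\Gamma$. By the pigeonhole principle, $p$ divides the numerator of a nonzero number $g_1^{e_1}\cdots g_r^{e_r}-1$ with all $|e_i|\leq y^{1/r}$. There are $O(y)$ such numbers, and each numerator has $O(y^{1/r})$ prime factors. So (c) fails for $O(t^{(1-\delta)(1+1/r)})$ primes $\mathfrak{P}$. The exponent is less than $1$, since $\delta>1/(r+1)$. Therefore some $\mathfrak{P}$ satisfies all three conditions.
\end{proof}

\begin{remark}\label{rem:CRT}
We will apply Proposition~\ref{prop:primes} several times with the same $\Gamma$, each time taking $C$ larger than all the primes found so far. The groups $(\F_p^*)^W$ then have pairwise coprime orders. So $\Gamma$ maps onto their \emph{product}.
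\end{remark}

\section{Strong approximation over $\Q$}\label{sec:Q}

\subsection{A warmup: type $A_2$}
The five cluster variables of type $A_2$ are
\[
x_1,\quad x_2,\quad \frac{1+x_2}{x_1},\quad\frac{1+x_1+x_2}{x_1x_2},\quad\frac{1+x_1}{x_2}.
\]
An integer point satisfies $x_1\mid1+x_2$ and $x_2\mid1+x_1$. So either some $x_i$ equals $-1$, or $|x_1|$ and $|x_2|$ differ by at most $1$. The integer points are therefore not Zariski dense, and strong approximation off $\{\infty\}$ fails.

Now invert some primes. Let $p_1,p_2\equiv3\pmod4$ be primes such that a group $\Gamma$ of units maps onto the squares modulo each $p_i$. We try $x_i=u_ip_i$ with $u_i\in\Gamma$. The congruences $x_2\equiv-1\pmod{p_1}$ and $x_1\equiv-1\pmod{p_2}$ can be solved exactly when
\[
\leg{p_2}{p_1}=\leg{p_1}{p_2}=-1,
\]
which quadratic reciprocity forbids. But if we take $x_1=u_1sp_1$, where $s$ is one of the inverted primes, then the second condition becomes $\leg{sp_1}{p_2}=-1$. This can be arranged through the class of $p_2$ modulo $s$.

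For instance, take $p_1=11$, $p_2=7$, $s=5$ and $\Gamma=4^{\Z}$. We find a point at which the five cluster variables are
\[
55,\quad 1792,\quad \tfrac{163}{5},\quad\tfrac{3}{160},\quad\tfrac1{32}.
\]
They all lie in $\Z[1/10]$.

\subsection{Four primes suffice}
Let $B$ have no isolated vertex. Write $b_{ik}=2^{e_k}a_{ik}$, where $2^{e_k}$ is the largest power of $2$ dividing the $k$th column. Thus for each $k$ some $a_{ik}$ is odd.

\begin{theorem}\label{thm:Q}
Let $K=\Q$, and suppose that $\gamma_k=c_k^{2^{e_k}}$ with $c_k\in\Q^*$ for each $k$. Let $S$ be a finite set of at least four primes, one of which is $2$. Let $\Sigma$ be a finite set of primes, disjoint from $S$, such that the $c_k$ are units outside $S\cup\Sigma$.

Then given points $\xi_v\in T(\Q_v)$ for $v\in\Sigma\cup\{\infty\}$, there is a point of $T(\Q)$ which is arbitrarily close to each $\xi_v$ and good at all primes outside $S\cup\Sigma$. In particular, the smooth locus of any affine cluster variety for this seed has strong approximation off $S$.
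\end{theorem}

The hypothesis on $\gamma_k$ holds for trivial coefficients. It holds for all coefficients if every column of $B$ has an odd entry. Note that $S$ does not contain the real place.

We first need to decide where to put the prime $s$.

\begin{lemma}\label{lem:order}
Write $k\to i$ if $a_{ik}$ is odd. We can renumber the vertices, and call some of them \emph{roots}, so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $k$ is not a root, then $k\to i$ for some $i>k$.
\item If $k$ is a root and $k\to i$, then $i<k$.
\item The sets $\{i:k\to i\}$ are disjoint for distinct roots $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the strongly connected components of this directed graph which have no outgoing edge, and choose one root in each. Every vertex has a directed path to a root. Number the vertices so that the distance to the set of roots weakly decreases. This gives (i). If $k$ is a root and $k\to i$, then $i$ lies in the component of $k$, and $i\neq k$ because $b_{kk}=0$. This gives (ii) and (iii).
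\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Number the vertices as in Lemma~\ref{lem:order}. If $k$ is not a root, let $f(k)>k$ be the largest $i$ with $k\to i$. Put
\[
Y_k=c_k\prod_ix_i^{a_{ik}},\qquad W_k=2^{e_k+1},
\]
so that $y_k=Y_k^{2^{e_k}}$. Fix a prime $s\geq5$ in $S$.

Let $\Gamma$ be a subgroup of finite index in the positive $S$-units. We choose it so that its elements are $W_k$-th powers for all $k$, and are as close to $1$ at the primes of $\Sigma$ as the approximation requires. Its rank is at least $4$.

\textbf{Step 1.} Choose rational numbers
\[
r_i=\pm s^{\epsilon_i}\prod_{\ell\in\Sigma}\ell^{\,v_\ell(\xi_{\ell,i})},
\]
where $r_i$ has the sign of $\xi_{\infty,i}$. By Lemma~\ref{lem:order}(iii), we can choose the $\epsilon_i\in\{0,1\}$ so that
\begin{equation}\label{eq:odd}
v_s(c_k)+\sum_{k\to i}\epsilon_i\quad\text{is odd for every root }k.
\end{equation}

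\textbf{Step 2.} We construct $x_k=r_kN_k$ for $k=1,\dots,n$ in turn. Here $N_k$ will be a product of two or three large primes, given by Proposition~\ref{prop:primes} with $L=\Q$ and $W=W_k$. We will arrange that $x_k$ is close to $\xi_{\ell,k}$ for $\ell\in\Sigma$, and that
\begin{equation}\label{eq:sign}
\leg{Y_k(x)}{p}=\leg{c_k}{p}\prod_{k\to i}\leg{x_i}{p}=-1\qquad\text{for all }k\text{ and all }p\mid N_k.
\end{equation}

Suppose that $N_1,\dots,N_{k-1}$ have been chosen. Let $P$ consist of their prime factors together with $S\cup\Sigma$. Choose $d\in\{2,3\}$; if $3\in\Sigma$, we require that $(-1)^d\equiv\xi_{3,k}/r_k\pmod3$. For each $\ell\in P$ we choose $W_k$-admissible units $\alpha^{(1)}_\ell,\dots,\alpha^{(d)}_\ell\in\Z_\ell^*$ as follows.
\begin{itemize}[leftmargin=*]
\item For $\ell=2$, let them all be $1+W_k$. For $\ell\in S\setminus\{2,s\}$, let them all be $-1$.

\item For $\ell\in\Sigma$, let their product be $\xi_{\ell,k}/r_k$. If $\ell\geq5$, this is possible because every unit is a product of two, and also of three, units which are not $1$ modulo $\ell$. If $\ell=3$, it is possible by the choice of $d$.

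\item Suppose that $\ell\mid N_h$ with $h<k$. Unless $h$ is a non-root with $f(h)=k$, let them all be $-1$. If $f(h)=k$, then $\leg{N_k}{\ell}$ is the only factor of $\leg{Y_h(x)}{\ell}$ which is not yet determined. Choose the units so that their product has the Legendre symbol required by \eqref{eq:sign}. This is possible because $\ell\geq5$, so that both values of the symbol occur on residues other than $1$.

\item Finally let $\ell=s$. If $k$ is not a root, let them all be $-1$. If $k$ is a root, then $D=c_k\prod_{k\to i}x_i$ is already known, by Lemma~\ref{lem:order}(ii). It is a unit outside $P$, and $v_s(D)$ is odd by \eqref{eq:odd}. By quadratic reciprocity, $p\mapsto\leg{D}{p}$ is a Dirichlet character. Its conductor involves only primes of $P$, and its component at $s$ is the Legendre symbol. Since $s\geq5$, we can choose each $\alpha^{(j)}_s\not\equiv1\pmod s$ so that this character equals $-1$ on $(\alpha^{(j)}_\ell)_{\ell\in P}$.
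\end{itemize}
For $j=1,\dots,d$, Proposition~\ref{prop:primes} gives a prime close to $(\alpha^{(j)}_\ell)_{\ell\in P}$. Each time, we take $C$ larger than all the primes used so far and all the $|b_{ij}|$. Let $N_k$ be the product of these $d$ primes. When the process ends, \eqref{eq:sign} holds for the non-roots by the third item, and for the roots by the fourth.

\textbf{Step 3.} Let $p\mid N_k$. Then $\F_p^*$ is the product of a cyclic group of order $W_k$ and the group $H_p=(\F_p^*)^{W_k}$, which has odd order. By \eqref{eq:sign}, the component of $Y_k(x)$ in the first factor is a generator. Raising to the power $2^{e_k}=W_k/2$, we get
\[
y_k(x)\in-H_p.
\]
Some $b_{ik}$ is nonzero, and it is prime to the order of $H_p$. So there is an $h\in H_p^n$ with $y_k(hx)=-1$ in $\F_p$, where $hx$ is the coordinatewise product. By Remark~\ref{rem:CRT}, there is a single $u\in\Gamma^n$ such that
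\[
y_k(ux)\equiv-1\pmod p\qquad\text{for all }k\text{ and all }p\mid N_k.
\]
At such a prime, $u_kx_k$ has valuation $1$ and the other coordinates are units. The derivative $\partial y_k/\partial x_i=b_{ik}y_k/x_i$ is a unit too. So $ux$ is good at $p$. At the remaining primes outside $S\cup\Sigma$, all of its coordinates are units. It is close to $\xi_\ell$ for $\ell\in\Sigma$, by the choice of $\Gamma$.

We may still multiply each $u_i$ by an element of the kernel of $\Gamma\to\prod_pH_p$. This kernel has rank at least $2$, so it is dense in $\R_{>0}$. Hence we can also make $ux$ close to $\xi_\infty$. The last statement of the theorem follows from Remarks~\ref{rem:cluster} and~\ref{rem:good} and Lemma~\ref{lem:transfer}.
\end{proof}

\section{Strong approximation over number fields}\label{sec:K}

We now allow any number field and any exchange system. In return, the set $S$ will depend on the system.

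\begin{theorem}\label{thm:K}
Let $F$ be an exchange system over a number field $K$. Then there is a finite set of places $S$ such that $X(F)$ has strong approximation off $S$. The same then holds for every smooth variety containing $X(F)$ as a dense open subset.
\end{theorem}

The Legendre symbols of the previous section will be replaced by power residue symbols in an auxiliary field, which the following lemma provides.

\begin{lemma}\label{lem:field}
Every number field $L_0$ is contained in a number field $L$ for which there is a multiple $W$ of $6$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $L$ contains $\mu_W$, and every prime ramified in $L$ divides $W$.
\item For every prime $\ell$ there is a $W$-admissible unit in $(\OO_L\otimes\Z_\ell)^*$.
\item For $\ell\nmid W$, every unit in $(\OO_L\otimes\Z_\ell)^*$ is a product of two $W$-admissible units.
\end{enumerate}
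\end{lemma}

\begin{proof}
Let $\ell$ divide $6\operatorname{disc}(L_0)$. The ramification indices above $\ell$ in the fields $L_0(\mu_{\ell^j})$ are unbounded. So we can choose $j=j(\ell)\geq1$ such that $L_0(\mu_{\ell^{j+1}})/L_0(\mu_{\ell^j})$ is ramified at some prime above $\ell$. Let $W=\prod_\ell\ell^{j(\ell)}$ and $L=L_0(\mu_W)$. Then (i) holds.

Let $\ell\mid W$ and $j=j(\ell)$. The extension $L/L_0(\mu_{\ell^j})$ is unramified above $\ell$. Hence $L(\mu_{\ell^{j+1}})/L$ is ramified at some place $w\mid\ell$. By local class field theory \cite[Chapter V]{Neukirch}, the units of $L_w$ map onto the inertia group. A unit $u$ acts on the $\ell$-power roots of unity with exponent $N_{L_w/\Q_\ell}(u)^{-1}$. So all these norms are $1$ modulo $\ell^j$, and one of them is not $1$ modulo $\ell^{j+1}$. Take this unit at $w$, and $1$ at the other places above $\ell$. This proves (ii) for $\ell\mid W$.

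If $\ell\nmid W$, then $\ell\geq5$ and $\ell$ is unramified in $L$, so the norm is surjective on units. Given a unit $\beta$, choose $\alpha$ with $N\alpha\not\equiv1$ and $N\alpha\not\equiv N\beta$ modulo $\ell$. Then $\alpha$ and $\beta/\alpha$ are admissible. This proves (iii) and the rest of (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
\textbf{Step 0.} We choose $S$. Since $F_k$ is a squarefree non-unit, there is a point $z_k=(z_{k,i})_{i\neq k}$ with coordinates in $\overline{K}^*$ at which $F_k$ vanishes and some partial derivative of $F_k$ takes a nonzero value $\delta_k$. Apply Lemma~\ref{lem:field} to the field generated over $K$ by all the $z_{k,i}$, and obtain $L$ and $W$. The field $L$ is totally complex.

Let $P_0$ be a finite set of at least $r(L)$ rational primes, including those dividing $W$, such that
\begin{itemize}[leftmargin=*]
\item the $z_{k,i}$, the $\delta_k$ and the nonzero coefficients of the $F_k$ are units outside $P_0$;
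\item the primes of $K$ above $P_0$ generate the class group of $K$.
\end{itemize}
Choose distinct primes $s_1,\dots,s_n\notin P_0$, greater than $W+1$, which split completely in $L$. Let $S$ consist of the archimedean places of $K$ and the places above $P_0\cup\{s_1,\dots,s_n\}$.

\textbf{Step 1.} Let $\Sigma$ be the set of places above a finite set $P_1$ of further rational primes, and let $\xi_v\in T(K_v)$ for $v\in\Sigma$. By Remark~\ref{rem:good}, we must approximate the $\xi_v$ by a point which is good outside $S\cup\Sigma$.

Using the assumption on the class group, choose $r_i\in K^*$ with the following valuations. At $v\in\Sigma$ it has valuation $v(\xi_{v,i})$. It has valuation $1$ at the places above $s_i$. It is a unit at all other finite places not above $P_0$.

Let $\Gamma$ be a subgroup of finite index in the subgroup of $\Q_{>0}$ generated by $P_0$. We choose it to consist of $W$-th powers which are sufficiently close to $1$ at the primes of $P_1$.

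\textbf{Step 2.} For $k=1,\dots,n$ in turn, we use Proposition~\ref{prop:primes} to choose two elements $\pi_k,\pi_k'\in\OO_L$, and we set
\[
x_k=r_k\,N_{L/K}(\pi_k\pi_k').
\]
We will arrange that $x_k$ is close to $\xi_{v,k}$ for $v\in\Sigma$, and that
\begin{equation}\label{eq:power}
x_i/z_{k,i}\ \text{ is a nonzero $W$-th power modulo $\pi_k$ and modulo $\pi_k'$, for all }i\neq k.
\end{equation}

Suppose that $x_1,\dots,x_{k-1}$ have been chosen. Let $P$ consist of $P_0$, $P_1$, the $s_j$, and the norms of the $\pi_h$ and $\pi_h'$ for $h<k$. For each $\ell\in P$ we choose two $W$-admissible units $\alpha_\ell,\alpha'_\ell\in(\OO_L\otimes\Z_\ell)^*$.

If $\ell\nmid W$, then $L/K$ is unramified above $\ell$, so $N_{L/K}$ is surjective on units. By Lemma~\ref{lem:field}(iii), we can then make $N_{L/K}(\alpha_\ell\alpha_\ell')$ equal to any given unit of $\OO_K\otimes\Z_\ell$. Our choices are as follows.
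\begin{itemize}[leftmargin=*]
\item For $\ell\in P_0$, take any admissible units.
\item For $\ell\in P_1$, require that $r_kN_{L/K}(\alpha_\ell\alpha'_\ell)=(\xi_{v,k})_{v\mid\ell}$.
\item If $\ell=N\pi$ with $\pi\in\{\pi_h,\pi_h'\}$, require that $r_kN_{L/K}(\alpha_\ell\alpha_\ell')\equiv z_{h,k}\pmod\pi$. This is possible because $\OO_L/\pi=\F_\ell$.
\end{itemize}

It remains to choose the units at the $s_j$. For $i<k$ let $t_i=x_i/z_{k,i}\in L^*$. This is a unit outside $P$. Write $(\cdot,\cdot)_w$ for the Hilbert symbol of order $W$ at a place $w$ of $L$. We claim that we can choose the $\alpha_{s_j}$ so that
\begin{equation}\label{eq:hilbert}
\prod_{\ell\in P}\prod_{w\mid\ell}(t_i,\alpha_\ell)_w=1\qquad\text{for all }i<k.
\end{equation}
To see this, fix a place $w_j$ above $s_j$, and let $\alpha_{s_j}$ be $1$ at the other places above $s_j$. The symbol at $w_j$ is tame. If $i\neq j$, then $t_i$ is a unit at $w_j$, so $(t_i,\alpha_{s_j})_{w_j}=1$. If $j<k$, then $t_j$ is a uniformizer at $w_j$, so $(t_j,\alpha_{s_j})_{w_j}$ can be made equal to any $W$-th root of unity. Thus the equations \eqref{eq:hilbert} can be solved independently of one another. We may then multiply $\alpha_{s_j}$ by a $W$-th power at $w_j$ to make it admissible, since $s_j>W+1$. We choose the $\alpha'_{s_j}$ in the same way.

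Now Proposition~\ref{prop:primes} gives $\pi_k$ close to $(\alpha_\ell)$, and then $\pi_k'$ close to $(\alpha_\ell')$. Each time, we take $C$ larger than all the primes used so far.

Hilbert symbols are locally constant, so \eqref{eq:hilbert} holds with $\pi_k$ in place of $\alpha_\ell$. The symbol $(t_i,\pi_k)_w$ is trivial at the complex places. It is also trivial at the finite places not above $P$, other than $(\pi_k)$, because both arguments are units there. By the product formula \cite[Theorem VI.8.1]{Neukirch}, it is trivial at $(\pi_k)$ as well. This says that $t_i$ is a $W$-th power modulo $\pi_k$. The same holds for $\pi_k'$.

This proves \eqref{eq:power} for $i<k$. For $i>k$, it is ensured by the third item above at the time when $x_i$ is chosen.

\textbf{Step 3.} All the residue fields $\OO_L/\pi_k$ and $\OO_L/\pi_k'$ are prime fields. By \eqref{eq:power} and Remark~\ref{rem:CRT}, there are $u_1,\dots,u_n\in\Gamma$ such that
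\[
u_ix_i\equiv z_{k,i}\pmod{\pi_k\pi_k'}\qquad\text{for all }i\neq k.
\]
The point $ux\in T(K)$ is still close to each $\xi_v$.

Let $\pi\in\{\pi_k,\pi_k'\}$. Then $N_{L/K}(\pi)$ generates the prime $\mathfrak{p}$ of $K$ below $(\pi)$. At $\mathfrak{p}$, the coordinate $u_kx_k$ has valuation $1$ and the other coordinates are units. Modulo $\pi$ we have $F_k(ux)\equiv F_k(z_k)=0$, and one partial derivative of $F_k$ at $ux$ is congruent to the unit $\delta_k$. So $ux$ is good at $\mathfrak{p}$. At all other places outside $S\cup\Sigma$, its coordinates are units.

This proves the first statement of the theorem. The second follows from Lemma~\ref{lem:transfer}.
\end{proof}

\section{The Hilbert property}\label{sec:hilbert}

\begin{definition}
Let $Y$ be a geometrically integral variety over $K$. A subset of $Y(K)$ is \emph{thin} if, outside a proper closed subvariety, it is contained in a finite union of sets $\phi_j(Y_j(K))$. Here each $Y_j$ is geometrically integral, and each $\phi_j:Y_j\to Y$ is dominant and generically finite of degree at least $2$. We say that $Y$ has the \emph{integral Hilbert property off $S$} if the $S$-integral points of some model of $Y$ do not form a thin set.
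\end{definition}

The argument which passes from approximation to the Hilbert property is due to Colliot-Th\'el\`ene and Ekedahl, see \cite[Sections 3.5 and 3.6]{Serre}. We include the integral version.

\begin{lemma}\label{lem:thin}
Let $Y$ be smooth and geometrically integral, with model $\mathcal{Y}$. Let $A\subset Y(K)$ be thin, and let $S$ be a finite set of places. Then there are a finite set $\Sigma$ of finite places, disjoint from $S$, and a nonempty open subset of $\prod_{v\in\Sigma}\mathcal{Y}(\OO_v)$ which does not meet $A$.
\end{lemma}

\begin{proof}
Shrink $Y$ so that the closed subvariety is removed and each $\phi_j$ is finite \'etale, and spread everything out over a localization of $\OO_K$. The geometric monodromy group of $\phi_j$ acts transitively on at least two points, so it contains an element with no fixed point. Let $v$ be a large place which splits completely in the field of constants of the Galois closure of $\phi_j$. By the Chebotarev theorem over finite fields, some point of $Y$ over the residue field at $v$ has no rational preimage. The $\OO_v$-points reducing to it form a nonempty open set, and none of them lifts to $Y_j(K_v)$. Choose such a place for each $j$, all distinct and outside $S$.
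\end{proof}

\begin{theorem}\label{thm:iff}
Let $Y$ be the smooth locus of an affine cluster variety over a number field. The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item No vertex is isolated.
\item $Y$ has strong approximation off some finite set of places.
\item $Y$ has the integral Hilbert property off some finite set of places.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:K} and Remark~\ref{rem:cluster} show that (1) implies (2).

Assume (2), and enlarge $S$ so that a given model has $\OO_v$-points for all $v\notin S$. Then the open set in Lemma~\ref{lem:thin} contains an $S$-integral point. So no thin set contains all the $S$-integral points, which is (3).

Finally, suppose that $k$ is isolated. Then $x_kx_k'=1+\gamma_k$, and we assume as usual that this exchange polynomial is nonzero. So $x_k$ is invertible on $Y$. For any model and any $S$, the values of $x_k$ at the $S$-integral points lie in a finitely generated subgroup of $K^*$, and hence in finitely many square classes. These points therefore lift to finitely many double covers $x_k=ct^2$, and (3) fails.
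\end{proof}

Over $\Q$ we get a statement about positive points which is uniform in the quiver and does not need finite generation.

\begin{corollary}\label{cor:positive}
Consider a cluster algebra with trivial coefficients and no isolated vertex. The points of $T(\Q)$ at which every cluster variable is a positive element of $\Z[1/210]$ do not form a thin set.
\end{corollary}

\begin{proof}
Let $A\subset T(\Q)$ be thin, and apply Lemma~\ref{lem:thin} to $T$ with $S=\{2,3,5,7\}$. Theorem~\ref{thm:Q} gives a point $x\notin A$ with positive coordinates, which lies in $T(\Z_p)$ for $p\in\Sigma$ and is good at all other primes $p>7$. By Remark~\ref{rem:cluster}, every cluster variable takes a value in $\Z[1/210]$ at $x$. These values are positive because mutation involves no subtraction.
\end{proof}

\section{Friezes, hypersurfaces and toric models}\label{sec:ex}

\subsection{Grassmannians and friezes}
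Let $2\leq k\leq m-2$, with $(k,m)\neq(2,4)$. By a \emph{frieze matrix} we mean a $k\times m$ matrix which begins with the identity matrix, and whose maximal minors on cyclically consecutive sets of columns all equal $1$. For $k=2$, the integer frieze matrices with positive maximal minors are the Conway--Coxeter friezes, and there are finitely many for each $m$. Inverting four primes changes the picture completely.

\begin{corollary}
Let $\Sigma$ be a finite set of primes greater than $7$. For each $p\in\Sigma$, let $A_p$ be a frieze matrix over $\Z_p$ with no vanishing maximal minor. Then there is a frieze matrix over $\Z[1/210]$, with all maximal minors positive, which is arbitrarily close to each $A_p$.
\end{corollary}

\begin{proof}
Scott \cite{Scott} proved that the homogeneous coordinate ring of the Grassmannian is a cluster algebra. The cyclically consecutive minors are its frozen variables, and all other maximal minors are cluster variables. It has a seed made of minors, whose mutable quiver is connected and has $(k-1)(m-k-1)\geq2$ vertices.

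Set the frozen variables to $1$. Each $A_p$ then gives a point of $T(\Q_p)$. Approximate these points by a positive point $x$, using Theorem~\ref{thm:Q}. Up to sign, the remaining entries of the corresponding frieze matrix are maximal minors. They are close to the entries of $A_p$ for $p\in\Sigma$, and they are integral at the other primes $p>7$ by Remark~\ref{rem:cluster}.
\end{proof}

\subsection{Hypersurfaces of Markoff--Hurwitz type}
Theorem~\ref{thm:K} does not require the exchange polynomials to be binomials.

\begin{corollary}
Let $G\in K[x_1,\dots,x_n]$. Suppose that for each $k$, the polynomial $F_k=G|_{x_k=0}$ is nonzero, squarefree and not a monomial. Then the smooth locus of the hypersurface
\[
t\,x_1x_2\cdots x_n=G(x_1,\dots,x_n)
\]
has strong approximation and the integral Hilbert property off some finite set of places.
\end{corollary}

\begin{proof}
The hypersurface is geometrically integral, since no $x_k$ divides $G$. The open set where $x_i\neq0$ for all $i\neq k$ is $\Spec R_k$, with $x_k'=t\prod_{i\neq k}x_i-(G-F_k)/x_k$. Apply Theorem~\ref{thm:K} and Lemma~\ref{lem:thin}.
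\end{proof}

For example, we may take $G=x_1^2+\dots+x_n^2$ with $n\geq3$. Here $t$ is a variable, and we make no claim about the Markoff--Hurwitz varieties obtained by fixing it.

\subsection{Varieties with a toric model}
Gross, Hacking and Keel \cite{GHK} describe cluster varieties as blowups of toric varieties along hypersurfaces in the toric boundary, with the strict transform of the boundary removed. Here is the local picture. Let $T'$ be a split torus with character lattice $M$. Let $\rho\in\Hom(M,\Z)$ be primitive, and let $f\in K[\ker\rho]$ be a nonzero squarefree non-unit. Choose a character $t$ with $\rho(t)=1$, and let $U(\rho,f)\supset T'$ be the smooth locus of
\[
\Spec K[\ker\rho][t,t']/(tt'-f).
\]

\begin{theorem}\label{thm:toric}
Let $Y$ be a smooth variety over $K$ containing $T'$ as a dense open subset. Suppose that the inclusion of $T'$ extends to morphisms $U(\rho_k,f_k)\to Y$ for $1\leq k\leq n$, and that $\rho_1,\dots,\rho_n$ generate $\Hom(M,\Z)$. Then $Y$ has strong approximation and the integral Hilbert property off some finite set of places.
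\end{theorem}

\begin{proof}
Define $\phi:T\to T'$ by $\phi(x)=\prod_k\rho_k(x_k)$. Since the $\rho_k$ generate, $\phi$ has a section. So it is surjective on $K_v$-points for every $v$.

The map $\phi^*$ embeds $\ker\rho_k$ as a direct summand of the lattice of monomials not involving $x_k$. Therefore the $F_k=\phi^*f_k$ form an exchange system. If $\rho_k(t)=1$, then $\phi^*t=x_k\mu$ for a monomial $\mu$ in the other variables. Setting $\phi^*t'=x_k'/\mu$ identifies $V_k$ with the product of $U(\rho_k,f_k)$ and a torus. So $\phi$ extends to a morphism $X(F)\to Y$. Now apply Theorem~\ref{thm:K} and Lemmas~\ref{lem:transfer} and~\ref{lem:thin}.
\end{proof}

\begin{remark}
If $Y$ is obtained by gluing the $U(\rho_k,f_k)$ along $T'$, then the fundamental group of $Y(\mathbb{C})$ is $\Hom(M,\Z)/\langle\rho_1,\dots,\rho_n\rangle$. For such $Y$, the hypothesis of Theorem~\ref{thm:toric} is exactly Minchev's necessary condition.
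\end{remark}

The number four in Theorem~\ref{thm:Q} comes from the sieve, and type $A_2$ shows that it cannot be replaced by zero, even if the real place is omitted.

\begin{question}
For which quivers does the cluster variety with trivial coefficients have strong approximation off $\{p,\infty\}$, for a single prime $p$? Are there quivers for which it holds off $\{\infty\}$?
\end{question}

\end{document}
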